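\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbf N}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\p}{\partial}

\title{Sharp dispersion for the wave and the Schr\"odinger equations outside strictly convex obstacles in all dimensions\\[2mm]
\large Dispersion optimale hors d'un obstacle strictement convexe en toute dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove $L^1\to L^\infty$ estimates, for all times and frequencies, for the Dirichlet wave and Schr\"odinger flows outside any smooth strictly convex obstacle in $\R^d$. For $d=2,3$ they are those of free space. For $d\ge4$ at most $(d-3)/3$ derivatives are lost, and a wave of frequency $1/h$ loses nothing before time $h^{-1/3+\epsilon}$. Outside a ball the full loss occurs at every time $t\ge Ch^{-1/3}$, and the Schr\"odinger flow is never bounded from $L^1$ to $L^\infty$.

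\medskip\noindent\textbf{R\'esum\'e.}
Hors de tout obstacle lisse strictement convexe de $\R^d$, les flots des ondes et de Schr\"odinger dispersent sans perte si $d=2,3$, et avec une perte d'au plus $(d-3)/3$ d\'eriv\'ees si $d\ge4$. La boule r\'ealise cette perte.
\end{abstract}

\section*{Version fran\c caise abr\'eg\'ee}
Ivanovici et Lebeau ont annonc\'e la dispersion sans perte en dimension $3$ et d\'ecouvert une perte au point de Poisson en dimension $d\ge4$. Le Th\'eor\`eme~\ref{thm:main} traite tout obstacle strictement convexe, en toute dimension: la perte vaut au plus $h^{-\gamma}$, o\`u $\gamma=\max(d-3,0)/3$. Le Th\'eor\`eme~\ref{thm:ball} montre que, pour la boule, elle est atteinte d\`es que $t\ge Ch^{-1/3}$ pour les ondes, et $t\ge Ch^{2/3}$ pour l'\'equation de Schr\"odinger. La preuve repose sur une estimation de type Kirchhoff, uniforme par rapport \`a la position de la source.

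\section{Introduction}

On $\R^d$, for $\chi\in C_0^\infty((0,\infty))$, the two linear flows decay according to
\begin{align}
\|\chi(h\sqrt{-\Delta_{\R^d}})e^{\pm it\sqrt{-\Delta_{\R^d}}}\|_{L^1\to L^\infty}&\le Ch^{-d}\min\{1,(h/|t|)^{\frac{d-1}2}\},\label{free1}\\
\|e^{it\Delta_{\R^d}}\|_{L^1\to L^\infty}&\le C|t|^{-d/2}.\label{free2}
\end{align}
We study these bounds in $\Omega=\R^d\setminus\Theta$, where $\Theta$ is a compact convex body whose boundary is smooth with positive definite second fundamental form. From now on $\Delta$ is the Dirichlet Laplacian of $\Omega$.

Strichartz estimates in $\Omega$ were obtained without dispersion in \cite{SS,I10}, and radial data outside a ball were treated in \cite{LSZ}. Ivanovici and Lebeau \cite{IL} announced that \eqref{free1} and \eqref{free2} persist when $d=3$, and sketched the proof for waves outside a ball. They also found that for a ball in dimension $d\ge4$, \eqref{free1} fails by a factor $h^{-(d-3)/3}$ at times $t\sim h^{-1/3}$, with an analogue for \eqref{free2}. Full proofs for the ball are in \cite{I20}, where the general obstacle is deferred; a cylinder is treated in \cite{II}. To our knowledge no proof has appeared for a general obstacle or for $d=2$, and no matching upper bound is known for $d\ge4$, even for the ball. The following theorem covers all these cases.

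\begin{thm}\label{thm:main}
Let $d\ge2$ and $\gamma=\max(d-3,0)/3$.
\begin{enumerate}
\item For every $K\ge0$, and all $h>0$ and $t\neq0$,
\[
\|\chi(h\sqrt{-\Delta})e^{\pm it\sqrt{-\Delta}}\|_{L^1(\Omega)\to L^\infty(\Omega)}\le C_Kh^{-d}\min\Big\{1,\Big(\frac h{|t|}\Big)^{\frac{d-1}2}\Big\}\Big(1+\frac{h^{-\gamma}}{(1+h^{-1/3}/|t|)^{K}}\Big).
\]
\item For all $t\ne0$,
\[
\|(1-\Delta)^{-\gamma/2}e^{it\Delta}\|_{L^1(\Omega)\to L^\infty(\Omega)}+\|\langle x\rangle^{-3\gamma}e^{it\Delta}\|_{L^1(\Omega)\to L^\infty(\Omega)}\le C|t|^{-d/2}.
\]
\end{enumerate}
In particular \eqref{free1} and \eqref{free2} hold in $\Omega$ for $d=2,3$, and \eqref{free1} holds in every dimension for $|t|\le h^{-1/3+\epsilon}$.
\end{thm}

For $d=3$ the endpoint Strichartz estimate for $e^{it\Delta}$ follows by \cite{KT}.

The loss comes from waves diffracted along the apparent contour, which may arrive in phase at the Poisson spot. Only deflections by angles $O(h^{1/3})$ carry a significant amplitude. So this focusing needs both the source and the observer to be at distance at least of order $h^{-1/3}$ from the obstacle. The next result extends the counterexamples of \cite{IL,I20} from one time scale to all later times.

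\begin{thm}\label{thm:ball}
Let $d\ge4$, let $\Theta$ be the unit ball, and let $\chi\ge0$, $\chi\not\equiv0$. There are $c,C>0$ such that for all small $h$:
\begin{itemize}
\item if $t\ge Ch^{-1/3}$, then $\|\chi(h\sqrt{-\Delta})e^{it\sqrt{-\Delta}}\|_{L^1\to L^\infty}\ge c\,h^{-d}(h/t)^{\frac{d-1}2}h^{-\gamma}$;
\item if $t\ge Ch^{2/3}$, then $\|\chi(h\sqrt{-\Delta})e^{it\Delta}\|_{L^1\to L^\infty}\ge c\,t^{-d/2}h^{-\gamma}$.
\end{itemize}
For each fixed $t\ne0$, neither exponent in Theorem~\ref{thm:main}(2) can be lowered. In particular $e^{it\Delta}$ is not bounded from $L^1$ to $L^\infty$.
\end{thm}

Thus Theorem~\ref{thm:main} is optimal in the class of strictly convex obstacles. We do not decide which obstacles other than the ball exhibit a loss.

As in \cite{IL,I20}, we start from Kirchhoff's formula and the Melrose--Taylor parametrix, and we deduce the Schr\"odinger bounds from the wave kernel. Proposition~\ref{prop:K} is a version of the Kirchhoff estimates of \cite{MT85} for a point source, uniform as the source approaches the boundary or infinity. Its decay in the shadow comes from finite speed of propagation. Lemma~\ref{lem:geo} then uses convexity in place of the explicit computations available for the ball.

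\section{General setting for the wave flow outside a strictly convex obstacle}\label{sec:set}

Put $n=d-1$, $\la=1/h$ and $\Gamma=\p\Theta$. Let $\nu$ be the unit normal pointing into $\Omega$. For $x\in\Omega$, let $x'$ be the nearest point of $\Gamma$ and $\de_x=|x-x'|$. We have
\begin{equation}\label{convex}
(p-q)\cdot\nu(p)\sim|p-q|^2\qquad(p,q\in\Gamma),
\end{equation}
and the lower bound remains true for $q\in\Theta$. The letter $K$ denotes an arbitrarily large exponent. Constants may depend on $\Theta$, $K$, the parameter $\eps$ below, the number of derivatives taken, and the support and finitely many derivatives of $\chi$. For a function of $(p,\la)$, $p\in\Gamma$, we write $f\in S(A;R)$ if $|\p_p^\alpha(\la\p_\la)^jf|\lesssim AR^{-|\alpha|}$ for all $\alpha,j$.

Let $G(\tau,x,y)$ be the kernel of $(-\Delta-(\tau+i0)^2)^{-1}$, and $G_0(\tau,|x-y|)$ its free analogue. Set
\[
g(r)=\la^{n-1}(\la r)^{\frac12-n}(1+\la r)^{\frac{n-1}2}.
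\]
Then $e^{-i\la r}G_0(\la,r)/g(r)$ is bounded, with all its derivatives under $r\p_r$ and $\la\p_\la$.

The Neumann operator $\N(\tau)$ maps $f$ to the normal derivative of the outgoing solution of the Helmholtz equation with boundary value $f$. The cut-off resolvent is holomorphic near $(0,\infty)$ and bounded in a sector $|\arg\tau|<c$, $|\tau|\le1$. Since $\Theta$ is non-trapping, it is polynomially bounded in a half-strip around $[1,\infty)$; see \cite{V,B}. By elliptic regularity and Cauchy's estimates,
\begin{equation}\label{crude}
\|(\tau\p_\tau)^j\N(\tau)\|_{H^{k+1}(\Gamma)\to H^k(\Gamma)}\lesssim(1+\tau)^{C_{j,k}}\qquad(\tau>0,\ k\ge1).
\end{equation}
Let $f_y$ be the trace of $G_0(\tau,|\cdot-y|)$ on $\Gamma$. Green's formula gives
\begin{equation}\label{kirch}
G-G_0=-\int_\Gamma G_0(\tau,|x-p|)\,\mu_y(\tau,p)\,dp,\qquad \mu_y=\p_\nu G(\tau,\cdot,y)=\p_\nu G_0(\tau,|\cdot-y|)-\N f_y .
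\end{equation}
The kernel of $\chi(h\sqrt{-\Delta})e^{it\sqrt{-\Delta}}$ is
\begin{equation}\label{stone}
U(t,x,y)=\frac1{\pi i}\int_0^\infty e^{it\tau}\chi(h\tau)\,(G-\overline G)(\tau,x,y)\,\tau\,d\tau .
\end{equation}
It is symmetric in $(x,y)$ and Schwartz in $t$, smoothly in $x,y\in\overline\Omega$. The free kernel satisfies
\[
|U_0|\lesssim\la^d(1+\la|x-y|)^{-n/2}\big(1+\la\big||t|-|x-y|\big|\big)^{-K}.
\]
Theorem~\ref{thm:main} will follow from one estimate. Set
\[
\ell=h+|x-y|+\de_x+\de_y,\qquad \de=\min(\de_x,\de_y),\qquad w_\ell(t)=\frac{|t|+h}\ell+\frac\ell{|t|+h}.
\]

\begin{prop}\label{prop:main}
For all $\la>0$, $x,y\in\Omega$ and $K\ge d$,
\begin{equation}\label{main}
\int_\R w_\ell(t)^K\,|(U-U_0)(t,x,y)|\,dt\lesssim\la^n(\la\ell)^{-n/2}L,\qquad L=1+\la^\gamma(1+\la^{1/3}/\de)^{-K}.
\end{equation}
\end{prop}

We make three preliminary observations.

\smallskip\noindent\emph{(a) Contribution of one phase.} Consider a term $e^{i\tau T}a(\tau)$ in $G-G_0$, with $T\gtrsim\ell$ and $(\tau\p_\tau)^ja=O(A)$ for all $j$. It contributes $O(\la^2A(1+\la||t|-T|)^{-\infty})$ to \eqref{stone}. Hence it contributes $O(\la A(T/\ell)^K)$ to the left side of \eqref{main}.

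\smallskip\noindent\emph{(b) It suffices to treat $\de_x,\de_y\ge\eps h$, for a small fixed $\eps$.} Let $\mathcal B=\{x\in\Omega:\de_x<\eps h\}$. On $\overline{\mathcal B}$ we have $\ell\sim h+|x-y|$ and $L\sim1$, so $U_0$ itself obeys \eqref{main} there. Fix $y$ and suppose that \eqref{main} holds when $\de_x=\eps h$. Fix $x_0\in\mathcal B$, put $\ell_0=\ell(x_0,y)$, and let $V(x)$ be the norm of $U(\cdot,x,y)$ in $L^1(w_{\ell_0}^Kdt)$. Define
\[
\beta(x)=\big(2-(\de_x/\eps h)^2\big)\langle\la(x-x_0)\rangle^{K+n}.
\]
The ratio $\ell(x,y)/\ell_0$ and its inverse are $O(\langle\la(x-x_0)\rangle)$, and $V=0$ on $\Gamma$. So $V\lesssim\la^n(\la\ell_0)^{-n/2}\beta$ on $\p\mathcal B$.

By Bernstein's inequality, $\Delta_xU=\p_t^2U$ has norm at most $C'\la^2V$, with $C'$ independent of $\eps$. Since $\Delta\de_x\ge0$, we have $\Delta\beta<-C'\la^2\beta$ in $\mathcal B$ for small $\eps$. Suppose $V/\beta$ has a positive maximum at $x_1\in\mathcal B$. Take a real-linear functional $F$ of norm one with $FU(\cdot,x_1,y)=V(x_1)$. Then $FU-\beta\,V(x_1)/\beta(x_1)$ is maximal at $x_1$, so $\Delta FU(x_1)<-C'\la^2V(x_1)$, a contradiction. Hence \eqref{main} holds at $x_0$. We apply this first with $\de_y\ge\eps h$ and then, using symmetry, with any $y$.

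\smallskip\noindent\emph{(c) Bounded frequencies.} Let $\la\le\la_0$ and $\de_x,\de_y\ge\eps h$, so that $\de_x+\de_y\sim\ell$. By \eqref{crude} and \eqref{kirch}, $G-G_0=e^{i\tau(\de_x+\de_y)}a(\tau)$, where
\[
|(\tau\p_\tau)^ja|\lesssim g(\de_x)g(\de_y)\lesssim\la^{2n-2}(\la\ell)^{-n/2}.
\]
Since $2n-1\ge n$, (a) gives \eqref{main}. From now on $\la$ is large.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{The kernel of the Neumann operator}

Call an operator negligible if its kernel is $O(\la^{-\infty})$ in $C^\infty(\Gamma\times\Gamma)$, with all its $\la$-derivatives. Let $\Phi(z)=\p_z\log Ai(e^{2\pi i/3}z)$. We use the parametrix in the following form; see \cite{MT} and \cite[Ch.~X]{T}, and the appendices of \cite{SV,G} for the formulation with a large parameter.

\begin{thm}[Melrose--Taylor]\label{thm:MT}
Up to a negligible operator, $\N(\la)$ is the sum of:
\begin{itemize}
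\item $\la$ times a classical semiclassical pseudodifferential operator of order $1$, microsupported away from the unit cosphere bundle;
\item finitely many operators whose kernels, in local coordinates, are
\[
\la^n\int_{\R^n}e^{i\la(\varphi(p,\xi)-\varphi(q,\xi))}\big(\la^{2/3}c_1\,\Phi(\la^{2/3}\xi_1)+c_0\big)\,d\xi .
\]
\end{itemize}
The $c_j(p,q,\xi,\la)$ are classical symbols of order $0$, supported in an arbitrarily small neighbourhood of a point where $p=q$ and $\xi_1=0$. The smooth real phase satisfies $\det\p_p\p_\xi\varphi\ne0$ and $|\nabla_p\varphi|^2=1+e_0\xi_1$, with $e_0(p,\xi)$ smooth and positive.
\end{thm}

The bounds on $\la$-derivatives of the remainder follow from its $O(\la^{-\infty})$ bound by interpolation with \eqref{crude}.

Fix a small $u_0>0$ and use geodesic polar coordinates $q=\exp_p(u\vartheta)$ on $\Gamma$. Let $\mathcal K$ be the class of kernels $e^{i\la u}g(u)k(p,u,\vartheta,\la)$ supported in $u\le u_0$, such that $k$ and all its derivatives under $\p_p,\p_\vartheta,u\p_u,\la\p_\la$ are $O((1+\la u^3)^{-K})$. The next factorization is akin to the damped square root approximation of \cite{ADL}.

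\begin{lem}\label{lem:N}
Up to a negligible operator, $\N=S_1(\Delta_\Gamma+\la^2)+\la^{4/3}S_2$ with $S_1,S_2\in\mathcal K$. Where $\la u\gtrsim1$, the kernel of this sum is $\la/u$ times a kernel in $\mathcal K$.
\end{lem}

\begin{proof}
By ellipticity, the first term of Theorem~\ref{thm:MT} is $S(\Delta_\Gamma+\la^2)$, where $\la S$ is pseudodifferential of order $-1$. The kernel of $S$ and its derivatives are $O(\la^{n-1}(\la u)^{1/2-n}(1+\la u)^{-K})$, so $S\in\mathcal K$ after a negligible truncation. The terms containing $c_0$ are pseudodifferential with kernels $O(\la^n(1+\la u)^{-K})$, so they lie in $\la\mathcal K$.

In $\operatorname{Im}z\le0$, $\Phi$ is a holomorphic symbol of order $1/2$. Hence
\[
\Phi_1(z):=\frac{\Phi(z)}{z-i}=\int_0^\infty\kappa(\eta)e^{-i\eta z}d\eta,\qquad|(\eta\p_\eta)^j\kappa|\lesssim\eta^{-1/2}(1+\eta)^{-K}.
\]
For a symbol $c$, let $S[c]$ have kernel
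\begin{align*}
&\la^{n-2/3}\int e^{i\la(\varphi(p,\xi)-\varphi(q,\xi))}c\,\Phi_1(\la^{2/3}\xi_1)\,d\xi\\
&\qquad=\la^{n-1/3}\int_0^\infty\!\!\int e^{i\la(\varphi(p,\xi)-\varphi(q,\xi)-\eta\xi_1)}c\,\kappa(\la^{1/3}\eta)\,d\xi\,d\eta .
\end{align*}
We have $(\Delta_q+\la^2)(e^{-i\la\varphi}c)=e^{-i\la\varphi}(-\la^2e_0\xi_1c+\la c')$ for a symbol $c'$, and $z\Phi_1=\Phi+i\Phi_1$. So the term containing $c_1$ equals $S[-c_1/e_0(q,\xi)](\Delta_\Gamma+\la^2)+\la^{4/3}S[c_2]$, with $c_2$ a bounded symbol. It remains to show that $S[c]\in\mathcal K$.

Write $\varphi(p,\xi)-\varphi(q,\xi)=u\,\varphi_1(p,u,\vartheta,\xi)$. Then $\varphi_1$ is smooth, $\varphi_1|_{u=0}=-\nabla_p\varphi\cdot\vartheta$, and $|\p_\xi\varphi_1|\sim1$. If $\la u\le1$, integration by parts in $\xi_1$ gives the bound $O(\la^{n-1})$.

Let $\la u\ge1$. Outside the range $\eta\sim u$, the $\xi$-gradient of the phase is $\gtrsim u+\eta$, and the contribution is $O(\la^{n-1}(\la u)^{-K})$. In that range put $\eta=u\eta'$. The phase becomes $\la u(\varphi_1-\eta'\xi_1)$. Its critical points in $(\eta',\xi)$ satisfy
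\[
\xi_1=0,\qquad\p_{\xi'}\varphi_1=0,\qquad\eta'=\p_{\xi_1}\varphi_1>0 .
\]
The map $\xi'\mapsto\nabla_p\varphi(p,0,\xi')$ parametrizes part of the unit sphere. So for $u=0$ there is at most one critical point, given by $\nabla_p\varphi=-\vartheta$ and $\eta'=e_0/2$, and it is nondegenerate. This persists for small $u$.

When $\xi_1=0$, the gradient lines of $\varphi$ are unit speed geodesics along which $\p_{\xi'}\varphi$ is constant. So the critical point is still given by $\nabla_p\varphi=-\vartheta$, and the critical value is $\la u$. Stationary phase gives $e^{i\la u}$ times a symbol of size
\[
\la^{n-1/3}\,u\,(\la u)^{-\frac{n+1}2}(\la^{1/3}u)^{-1/2}(1+\la^{1/3}u)^{-K}\sim g(u)(1+\la^{1/3}u)^{-K}.
\]
In all three regions the derivatives obey the same bounds. The last assertion follows from $|\nabla_qu|=1$ and $\la^{4/3}=(\la/u)\,\la^{1/3}u$.
\end{proof}

\subsection{The normal derivative of the Green function}

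For $p\in\Gamma$ put
\[
s=|y-p|,\quad\om_y=\frac{y-p}s,\quad b=\om_y\cdot\nu(p),\quad\si_y=|b|+h^{1/3},\quad R_y=\min(s,\si_y).
\]
The shadow is $\{b<0\}$, and we write $b_-=\max(-b,0)$. Differentiating $sb=(y-p)\cdot\nu(p)$ gives $|\nabla b|\lesssim1+|b|/s$ and $b\in S(\si_y;R_y)$. We will also use
\begin{equation}\label{taylor}
|y-p-Z|=s-\om_y\cdot Z+s^{-1}|Z\wedge\om_y|^2H(Z/s,\om_y)\qquad(|Z|\le s/2),
\end{equation}
where $H$ is smooth and positive.

\begin{prop}\label{prop:K}
If $\de_y\ge\eps h$, then $e^{-i\la s}\mu_y\in S\big(\la g(s)\si_y(1+\la b_-^3)^{-K};R_y\big)$.
\end{prop}

\begin{proof}
In Steps 1--3 we assume only that $\la s\ge\eps$, and we prove the bound without the factor $(1+\la b_-^3)^{-K}$. The term $\p_\nu G_0=-b\,\p_sG_0$ satisfies it. So does the negligible part of $\N f_y$; for distant $y$, note that $|q-y|-s$ is bounded in $C^\infty$. Let $\tilde\si=\si_y+(\la s)^{-1/2}$. We first show that
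\begin{equation}\label{Nf}
e^{-i\la s}\N f_y\in S(\la g(s)\tilde\si;R_y).
\end{equation}
Split $f_y$ with a cutoff $\chi_p(q)=\chi_0(u/s)$, equal to $1$ for $u\le cs/2$ and to $0$ for $u\ge cs$, where $c$ is small.

\smallskip\noindent\emph{Step 1: the part $\chi_pf_y$.} Let $Y=(q-p)/u$, so that $Y=\vartheta+O(u)$ and $|Y|^2=1+O(u^2)$. By \eqref{taylor}, the phase is
\[
\phi=\la(u+|q-y|-s)=\la u\Big(\tfrac12(1-|Y|^2)+\tfrac12|\om_y-Y|^2+\tfrac us|Y\wedge\om_y|^2H\Big).
\]
Put $\Lambda=\la u|\vartheta-\om_y|^2$ and $W=1+\la u^3$. Express $\vartheta$ in a local orthonormal frame, and differentiate in $p$ with $u$ and the coordinates of $\vartheta$ fixed.

If $|b|\le1/2$, choose the first frame vector $e_1$ along the tangential part $\om_y^T$. This frame is in $S(1;R_y)$, and $\phi/\la u$ is a quadratic form in $(\vartheta-e_1,b,u)$ with smooth coefficients. If $|b|>1/2$, then $\Lambda\sim\la u$ and any smooth frame will do. In both cases all derivatives of $\phi$ under $R_y\p_p$, $u\p_u$ and $\la\p_\la$ are $O(\Lambda+W)$; here we used $\la uh^{2/3}\le W$. Moreover,
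\[
u\p_u\phi=\tfrac12\la u\,|\p_uq-\om_y(q)|^2\ge c\Lambda-CW .
\]

Since $1-|\nabla_\Gamma|q-y||^2=b(q)^2$, both $(\Delta_\Gamma+\la^2)(\chi_pf_y)$ and $\la^{4/3}\chi_pf_y$ equal $e^{i\la|q-y|}$ times an amplitude of size
\[
\la^2g(s)\big(b(q)^2+h/s+h^{2/3}\big).
\]
Now $b(q)$ is a combination of $b$ and $u$ with coefficients smooth in $(p,\vartheta,\om_y,u,u/s)$. So this amplitude and its derivatives are $O(\la^2g(s)\tilde\si^2W)$.

Integrate by parts using the operator $(1+\dot\phi^2)^{-1}(1-i\dot\phi\,u\p_u)$, where $\dot\phi=u\p_u\phi$. Each step gains a factor $(1+\Lambda)^{-1}$ and costs powers of $W$, which the decay of $S_1$ and $S_2$ absorbs. Hence the integral and its normalized derivatives are bounded by $\la^2g(s)\tilde\si^2$ times
\[
\int_0^{cs}\!\!\int g(u)(1+\Lambda)^{-K}W^{-K}u^{n-1}d\vartheta\,du\lesssim\int_0^s\frac{(\la u)^{-1/2}\,du}{(1+\la ub^2+\la u^3)^{2}}\lesssim\frac1{\la\tilde\si}.
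\]

\smallskip\noindent\emph{Step 2: the part $(1-\chi_p)f_y$.} If $u_0$ is small, this part occurs only for small $s$. Use geodesic normal coordinates at $y'$ to regard $p,q$ as points of $\R^n\subset\R^d$. Put
\[
\hat y=(0,\de_y),\qquad\varrho=|q-\hat y|\sim|q-y|,\qquad\hat s=|p-\hat y|\sim s .
\]
On the support, $|p-q|\sim s+\varrho$. Let now $W=1+\la(s+\varrho)^3$, and let $\psi_0=|p-q|+\varrho-\hat s$. If $\alpha$ is the angle between $q-p$ and $\hat y-q$, the law of cosines gives
\begin{equation}\label{psi0}
\psi_0\sim\varrho(1-\cos\alpha)\gtrsim\frac1\varrho\Big(\de_y^2+\frac{|p\wedge q|^2}{|p-q|^2}\Big),\qquad\psi_0\gtrsim\varrho\ \text{ if }\varrho\ge2\hat s .
\end{equation}
In particular $\psi_0\gtrsim\de_y^2/\varrho+\de_y^2/s$.

Taylor expansion of the squared distances shows that $u-|p-q|$, $|q-y|-\varrho$ and $s-\hat s$ are $O((s+\varrho)^3+\de_y\varrho+\de_ys)$, with all their derivatives under $s\p_p$ and $\varrho\p_q$. After multiplication by $\la$ this is $O(W(1+\la\psi_0)^{1/2})$. We may therefore take $\la\psi_0$ as the phase and move these corrections into the amplitude.

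The field $V=\varrho\,|p-q|^{-1}(q-p)\cdot\p_q$ satisfies $V\varrho=-\varrho\cos\alpha$ and $V\cos\alpha=-\sin^2\alpha$. Also $V\psi_0=\varrho(1-\cos\alpha)\sim\psi_0$, and hence $V^j\psi_0=O(\psi_0)$. So each integration by parts along $V$ gains $(1+\la\psi_0)^{-1/2}$, at the cost of powers of $W$.

Derivatives in $p$ cost only powers of $W$ and $1+\la\psi_0$, as we now check.
\begin{itemize}
\item If $\de_y\ge\hat s/2$, then $\psi_0\sim s+\varrho$, and we differentiate with $q$ fixed.
\item Otherwise $|p|\sim s$, and the fields $s\p_p$ are spanned by rotations and the dilation. After an integration by parts in $q$, these act jointly on $(p,q)$. Rotations annihilate $\psi_0$. The dilation maps it to $\psi_0-\de_y^2/\varrho+\de_y^2/\hat s$, which is $O(\psi_0)$ with all its derivatives under these fields and $V$.
\end{itemize}
By Lemma~\ref{lem:N}, the integral and its normalized derivatives are thus
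\[
\lesssim\frac\la s\,g(s)\int g(\varrho)(1+\la\psi_0)^{-K}dq .
\]
By \eqref{psi0}, a dyadic shell in $\varrho$ contributes $O((\varrho/\la)^{1/2})$ to the last integral, with a further factor $(1+\la\varrho)^{-2}$ if $\varrho\ge2\hat s$. The total is $O(\la g(s)(\la s)^{-1/2})$. This proves \eqref{Nf}.

\smallskip\noindent\emph{Step 3: replacing $\tilde\si$ by $\si_y$.} If $s\gtrsim h^{1/3}$, then $\tilde\si\sim\si_y$. The same holds if $s\ll h^{1/3}$ and $\de_y\ge h^{2/3}$, because then $b\gtrsim\de_y/s\ge(\la s)^{-1/2}$.

There remains the case $\de_y\le h^{2/3}$, $s\le h^{1/3}$. The image point $\check y=2y'-y$ lies inside $\Theta$, so $G_0(\la,|\cdot-\check y|)$ is outgoing in $\Omega$. Hence
\[
\mu_y=\p_\nu G_0(\la,|\cdot-y|)-\p_\nu G_0(\la,|\cdot-\check y|)-\N(f_y-f_{\check y}).
\]
We have $|q-\check y|^2-|q-y|^2=4\de_y(q-y')\cdot\nu(y')$. So $|q-\check y|-|q-y|$ is $O(\de_y\varrho)$, with its derivatives under $\varrho\p_q$. Also $(\check y-p)\cdot\nu(p)=-sb+O(s^2)$. Therefore the second term satisfies the desired bound.

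Moreover $f_y-f_{\check y}=e^{i\la|q-y|}g(\varrho)k$, where $k$ and its derivatives are $O(\la^{1/3}\varrho\,(1+\la^{1/3}\varrho)^C)$. We have $\varrho\sim s$ in Step 1, and $\varrho/s\lesssim1+\la\psi_0$ in Step 2. So both steps apply to $f_y-f_{\check y}$, with a gain $\la^{1/3}s$. Finally $\la^{1/3}s\,\tilde\si\lesssim\si_y$.

\smallskip\noindent\emph{Step 4: the shadow.} Let $\de_y\ge\eps h$, $b<0$ and $\la|b|^3\ge1$. The obstacle contains a ball of fixed radius $r_0$ tangent to $\Gamma$ at $p$. Hence $s\ge2r_0|b|$. The shortest path from $p$ to $y$ around this ball begins with a circular arc of angle at least $\arcsin|b|$. Projecting that path onto the segment $[p,y]$ gives
\[
\operatorname{dist}_\Omega(p,y)-s\ge r_0(\arcsin|b|-|b|)\ge c|b|^3 .
\]
Fix $\alpha$ and $j$, and put $F(\tau)=(\tau\p_\tau)^j\p_p^\alpha(e^{-i\tau s}\mu_y)$ for $\tau\in\R$. By finite speed of propagation, $F=\int e^{i\tau t}\check F(t)dt$ with $\check F$ supported in $t\ge T:=c|b|^3$.

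Let $A=\la g(s)\si_yR_y^{-|\alpha|}$. For $|\tau|\ge\la^{1/2}$, Steps 1--3 give $|F|\lesssim A(|\tau|/\la+\la/|\tau|)^C$. For $|\tau|\le\la^{1/2}$, \eqref{crude} and $\de_y\ge\eps h$ give $|F|\lesssim\la^C|\tau|^{-C}\langle s\rangle^{-n/2}$. Also $A\gtrsim\la^{-C}\langle s\rangle^{-n/2}$. So, for a large integer $k$,
\[
F_1(\tau)=\Big(\frac{\la\tau}{(\tau+i\la)^2}\Big)^kF(\tau)
\]
is $O(A)$ on $\R$, and its derivatives satisfy $F_1^{(i)}=O(A\la^{-i})$ on $[\la/2,2\la]$. The new factor is bounded and holomorphic in the upper half-plane, so $\check F_1$ is still supported in $t\ge T$.

Let $\zeta$ be a Schwartz function whose Fourier transform equals $1$ near $0$ and is supported in $(-1,1)$. Its moments of positive order vanish, so Taylor's formula gives
\[
0=\int F_1(\la-\tau)\,T\zeta(T\tau)\,d\tau=F_1(\la)+O(A(\la T)^{-K}).
\]
As $|F_1(\la)|=2^{-k}|F(\la)|$, the proof is complete.
\end{proof}

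\subsection{The Kirchhoff integral}

Let $\de_x,\de_y\ge\eps h$. Define $r=|x-p|$, $\om_x=(x-p)/r$ and $a=\om_x\cdot\nu$. Set
\begin{gather*}
\psi=r+s,\qquad v=\om_x+\om_y=-\nabla\psi,\qquad\theta=|v|,\qquad m=v\cdot\nu=a+b,\\
\rho=\frac{rs}{r+s},\qquad D=\Big(\frac\rho\la\Big)^{1/2},\qquad\si=\si_y+\frac D\rho .
\end{gather*}
Here $D$ is the radius of the Fresnel zone and $\theta$ measures the deflection at $p$. We have $\min_\Gamma\psi\sim\ell$, $\si\lesssim1$ and $\la\si^3\ge1$. Also $\min(\rho,\si)\lesssim R_y$, because $\si\gg\si_y$ forces $\rho\ll h^{1/3}$. By Proposition~\ref{prop:K}, for $\tau\sim\la$ the integrand in \eqref{kirch} is $e^{i\tau\psi}$ times an element of
\[
S\big(\la^{n-1}(\la\psi)^{-n/2}\,\si_yD^{-n}(1+\la b_-^3)^{-K};\ \min(\rho,\si)\big).
\]
For $z\in T_p\Gamma$ define
\begin{gather*}
Q_p(z)=D^{-2}\big(|z\wedge\om_y|^2+(\si+\theta)^2|z|^2\big)+(\si^{-2}+\la\theta)|z|^2,\\
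M(p)=2+\la b_-^3+\la\sup\{v\cdot z:Q_p(z)\le1\}.
\end{gather*}

The metric $Q$ is slowly varying. To see this, move from $p$ by a coordinate vector $z$ with $Q_p(z)\le c^2$. Then $|z|\lesssim c\min(\si,D/\si)$, and $D/\si\le\rho$. The displacement in $\R^d$ is $Z=z+O(|z|^2)$, and $|z|^2\lesssim cD$. So $|Z\wedge\om_x|+|Z\wedge\om_y|\lesssim cD$. Therefore $\om_x$, $\om_y$ and $v$ change by $O(cD/\rho)$, while $b$ changes by $O(c\si_y)$. Since $D/\rho\le\si$ and $\la D/\rho=1/D\le\si^2D^{-2}+\si^{-2}$, the forms $Q$ at the two points are comparable. So are $\rho$, $\si$, $\si_y$ and $1+\la b_-^3$.

Hence there is a partition of unity adapted to $Q$-balls $B_j$ of small fixed radius, with centres $p_j$ and bounded overlap \cite[\S1.4]{H}. Choose linear coordinates in which $B_j$ is the unit ball. In them the amplitude and its derivatives are bounded by its size at $p_j$. By \eqref{taylor} for $x$ and for $y$, and since $\la\theta|z|^2\lesssim1$, the function $\la(\psi-\psi(p_j)+v(p_j)\cdot z)$ is bounded with all its derivatives. In particular $M(p)\sim M(p_j)$ and $\la|\psi-\psi(p_j)|\lesssim M(p_j)$ on $B_j$. Integrating by parts against the linear phase, we obtain
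\begin{equation}\label{boxes}
G-G_0=\sum_je^{i\tau\psi(p_j)}a_j(\tau),\qquad|(\tau\p_\tau)^ka_j|\lesssim\la^{n-1}(\la\ell)^{-n/2}\int_{B_j}\si_yD^{-n}M(p)^{-K}dp .
\end{equation}

For $M\ge2$, write $A\prec B$ if $A\le CM^CB$.

\begin{lem}\label{lem:geo}
Let $E=\{p:M(p)\le M\}$ and $E^*=\{p\in E:\si\le M^{C_1}D\}$, where $C_1$ is a large constant. Then:
\begin{enumerate}
\item[(i)] $\psi\prec\ell$ on $E$;
\item[(ii)] $\int_{E\setminus E^*}\si_yD^{-n}dp\prec1$;
\item[(iii)] $\int_{E^*}\si_yD^{-n}dp\prec\la^\gamma$, and $E^*$ is empty unless $\la^{1/3}\prec\de$.
\end{enumerate}
\end{lem}

\begin{proof}
We choose in turn a large $C_0$, large $C_1$ and $C_2$, and a small $c$. If $M\ge\la^c$, all the claims follow from $D,\de,\ell\gtrsim h$. So assume $M\le\la^c$.

\smallskip\noindent\emph{The set $E^*$.} There $\rho=\la D^2\ge M^{-2C_1}\la^{1/3}$, which is large. So $\rho\sim\de$ on all of $\Gamma$, and $\la^{1/3}\prec\de$. Since $y$ is distant, strict convexity gives $|\nabla b|\sim1$ where $|b|\le1/2$. Thus $\{|b|\le\eta\}$ has area $O(\eta)$. The integral over $E^*$ is therefore $\prec\min(D,1)^2D^{-n}$. As $h^{1/3}\prec D$, this is $\prec\la^\gamma$, which proves (iii).

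\smallskip\noindent\emph{Consequences of $M(p)\le M$.} On $E$ we have $\la|v\cdot z|\le MQ_p(z)^{1/2}$ for all tangent vectors $z$. Take $z=v^T$ and $z=\om_y^T$, and note that $v\cdot\om_y=\theta^2/2$. This gives
\begin{align}
|v^T|&\lesssim M\big(D/\rho+(\la\si)^{-1}+(\theta/\la)^{1/2}\big),\label{vT}\\
|\theta^2/2-mb|&\lesssim M\big((\si+\theta)D/\rho+(\la\si)^{-1}+(\theta/\la)^{1/2}\big).\label{vL}
\end{align}
Since $|mb|\le\theta\si$, $D/\rho\le\si$ and $h\le\si^3$, \eqref{vL} implies $\theta\lesssim M\si$. With $\theta_0=D/\rho+(\la\si^2)^{-1}$, it follows that
\begin{equation}\label{both}
|v^T|+\si^{-1}|\theta^2/2-mb|\lesssim M^2\big(\theta_0+(\theta\theta_0)^{1/2}\big).
\end{equation}

\smallskip\noindent\emph{Reflected rays: the compact set $E'=E\cap\{\theta\ge M^{C_0}\theta_0\}$.} Here
\begin{equation}\label{large}
\si\rho/D\gtrsim M^{C_0-1},\qquad\la\si^3\gtrsim M^{C_0-1}.
\end{equation}
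So $|b|\sim\si$ and $\la|b|^3>M$, whence $b>0$. The right side of \eqref{both} is a small multiple of $\theta$. Hence $m/\theta$, $\theta/2b$ and $a/b$ are all close to $1$.

Let $p$ maximize $\psi$ on $E'$. The convex set $\mathcal C=\{q\in\Theta:\psi(q)\le\psi(p)\}$ contains $E'$ and every minimum point of $\psi|_\Gamma$. Let $\om=\om_x(p)$ if $r\le s$, and $\om=\om_y(p)$ otherwise. Take $p+Z\in\mathcal C$ with $|Z|\le\rho/2$, and put $\eta=-Z\cdot\nu(p)$. Then $\eta\gtrsim|Z|^2$ by \eqref{convex}. By \eqref{taylor},
\[
m\eta+c'\rho^{-1}|Z\wedge\om|^2\le v\cdot Z^T\le M\la^{-1}Q_p(Z^T)^{1/2}.
\]
Since $\om\cdot\nu\sim\theta\sim\si$, we have $\si|Z^T|+|Z^T\wedge\om_y|\lesssim|Z^T\wedge\om|\le|Z\wedge\om|+\eta$. Therefore
\[
\la\si\eta+D^{-2}|Z\wedge\om|^2\lesssim M\big(D^{-1}|Z\wedge\om|+D^{-1}\eta+(\la\si\eta)^{1/2}\big).
\]
By \eqref{large}, $M/D\ll\la\si$, so the term $M\eta/D$ can be absorbed on the left. We conclude that
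\[
\eta\lesssim\frac{M^2}{\la\si}\lesssim D,\qquad|Z\wedge\om|\lesssim MD,\qquad|Z|\lesssim\min\Big(\frac{MD}\si,\frac M{(\la\si)^{1/2}}\Big)\ll\min(\rho,\si).
\]
Since $\mathcal C$ is convex and contains $p$, these bounds hold on all of $\mathcal C$.

In particular $\psi(p)\lesssim\min_\Gamma\psi$, which gives (i) on $E'$. Also $D\sim D(p)$ and $\si_y\lesssim\si(p)$ on $E'$, and $E'$ lies in a cylinder of radius $O(MD)$ and length $O(MD/\si)$. The part of a convex hypersurface inside a convex body has area at most that of the boundary of the body. So $E'$ has area $\prec D^n/\si$, and its contribution is $\prec1$.

\smallskip\noindent\emph{Nearly straight rays: $\theta<M^{C_0}\theta_0$.} The points with $\rho\le M^{C_2}h$ have area $\prec h^n$. They contribute $\prec1$ and satisfy $\psi\le|x-y|+4\rho\prec\ell$. At the other points $\theta\le1/10$, so $\psi\sim|x-y|$. This completes (i).

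The points with $D\ge M^{-C_2}$ trivially contribute $\prec1$. We are left with points where $D<M^{-C_2}$ and $\si>M^{C_1}D$. At these points
\begin{equation}\label{small}
\rho\theta\prec D+D^2/\si^2,\qquad\rho\theta\ll1,\qquad\rho|v^T|\prec D,
\end{equation}
the last by \eqref{vT}. Let $e=(x-y)/|x-y|$, and let $\pi$ be the orthogonal projection onto $e^\perp$. Then
\begin{equation}\label{proj}
\pi(p-x)=\pi(p-y)=-\rho\,\pi v,\qquad|\om_x-e|+|\om_y+e|\lesssim\theta .
\end{equation}
We first show that each dyadic range of $\rho$ contributes $\prec1$.

\emph{Case A: $\si^2\ge D$.} Here $\theta\prec D/\rho$. By \eqref{proj}, the points lie in two cylinders around the line $xy$, of radius $\prec D$ and length $O(\rho)$. So they have area $\prec\rho D^{n-1}$, and projection onto $e^\perp$ gives $\int|e\cdot\nu|\,dp\prec D^n$. Moreover $\si_y\prec|e\cdot\nu|+D/\rho$. Indeed, $|b|\le|e\cdot\nu|+C\theta$; and if $\si\sim h^{1/3}$, then $D\lesssim h^{2/3}$, so that $h^{1/3}\lesssim D/\rho$. The contribution is therefore $\prec1$.

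\emph{Case B: $\si^2<D$.} Fix also a dyadic range of $\si$. Then $|e\cdot\nu|\prec\si$, and $\si<M^{-C_2/2}$. The contour $\Sigma=\{e\cdot\nu=0\}$ is a smooth hypersurface of $\Gamma$ transverse to $e$. The map $\pi$ sends it diffeomorphically onto a smooth convex hypersurface of $e^\perp$ with normal $\nu$. All this is uniform in $e$.

Write $p=\exp_{p_0}(ue)$ with $p_0\in\Sigma$ and $|u|\prec\si$. Then $\pi p=\pi p_0+O(u^2)$ and $\nu(p)=\nu(p_0)+O(|u|)$. Insert $v=m\nu+v^T$ in \eqref{proj}. Since $u^2\prec D$ and $\rho|mu|\prec D$, \eqref{small} gives
\[
|\pi x-\pi p_0-\rho m\,\nu(p_0)|\prec D,\qquad|\rho m|\ll1 .
\]
The nearest point projection onto $\pi\Sigma$ is Lipschitz in a tubular neighbourhood. So $p_0$ is confined to a set of diameter $\prec D$. The area is $\prec\si D^{n-1}$, and the contribution is $\prec\si^2/D$. This sums over dyadic $\si\lesssim D^{1/2}$ to $\prec1$.

\smallskip\noindent\emph{Summation over $\rho$.} Consider separately the points nearer to $x$ and those nearer to $y$. Call the nearer point $x_*$, with foot $x_*'$ and height $\de_*$, so that $|x_*-p|\sim\rho$. Only $O(1)$ dyadic ranges with $\rho\gtrsim1$ occur, so we may assume that $\rho$ is small. Then
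\begin{equation}\label{height}
(x_*-p)\cdot\nu(p)=\de_*\,\nu(x_*')\cdot\nu(p)-(p-x_*')\cdot\nu(p).
\end{equation}
The two terms on the right are comparable to $\de_*$ and to $|p-x_*'|^2$.

In Case B we have $\rho\ge h^{1/3}$ and $|a|+|b|\prec D^{1/2}$. So the left side of \eqref{height} is $\prec\rho^2(h^{1/3}/\rho)^{3/4}$ in modulus. This forces $\rho\prec h^{1/3}$ or $\rho^2\sim\de_*$. Only $O(\log M)$ ranges occur.

In Case A, $p-x_*$ is within $\prec D$ of a multiple of $e$ of length $\sim\rho$. Also $(x_*-p)\cdot\nu(x_*')\sim\de_*+\rho^2$ by \eqref{convex}. Put $\beta=|e\cdot\nu(x_*')|$. Then either $\de_*+\rho^2\sim\beta\rho$, which allows $O(1)$ ranges, or
\[
\de_*+\rho^2+\beta\rho\prec D .
\]
In the latter case $\rho\prec h^{1/3}$, so also $h^{1/3}\rho\prec D$. By \eqref{height} and the identity $sb=ra-(x-y)\cdot\nu(p)$, we have $|b|\lesssim\de_*/\rho+\rho+\beta$. The area bound of Case A then shows that the range contributes
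\[
\prec(\de_*+\rho^2+\beta\rho+h^{1/3}\rho)/D .
\]
Each of these four terms is a constant times a nonzero power of $\rho$, and is $\prec1$ on the ranges considered. So their dyadic sum is $\prec1$. This proves (ii).
\end{proof}

Apply the lemma with dyadic $M$, and take the exponent in \eqref{boxes} large. This gives
\[
\sum_j\Big(\frac{\psi(p_j)}\ell\Big)^K\sup|(\tau\p_\tau)^ka_j|\lesssim\la^{n-1}(\la\ell)^{-n/2}L .
\]
With observations (a)--(c) of Section~\ref{sec:set}, this proves Proposition~\ref{prop:main}.

\subsection{End of the proof}\label{sec:end}

By Bernstein's inequality, \eqref{main} implies
\[
|U-U_0|\lesssim\la^d(\la\ell)^{-n/2}L\,w_\ell(t)^{-K}.
\]
We have $\de\le\ell$, and the ratio of $\ell$ to $|t|+h$ lies between $1/w_\ell(t)$ and $w_\ell(t)$. Using the bound with $K+d$ in place of $K$, and adding \eqref{free1}, we obtain part (1).

For part (2), take $\chi_1\in C_0^\infty((0,\infty))$ equal to $1$ on the support of $\chi$. The kernel of $\chi(h\sqrt{-\Delta})e^{it\Delta}$ is $\int k(t')U(t',x,y)\,dt'$, where
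\[
k(t')=\frac1{2\pi}\int e^{-it\tau^2-it'\tau}\chi_1(h\tau)\,d\tau,\qquad|k(t')|\lesssim\frac{\la\,w_T(t')^{-K}}{(1+\la^2|t|)^{1/2}},\qquad T=h+\la|t| .
\]
The bound on $k$ follows from stationary phase and integration by parts. By \eqref{main}, this kernel differs from the free one by at most
\begin{equation}\label{schr}
C\la^d(1+\la^2|t|)^{-d/2}\min(T/\ell,\ell/T)\,L .
\end{equation}
Without the factor $L$, the sum of \eqref{schr} over dyadic $\la$ is $O(|t|^{-d/2})$. This is clear for the terms with $\la^2|t|\le1$. For the others, put $\ell_1=\ell-h$, which does not depend on $\la$, and use
\[
\min(T/\ell,\ell/T)\lesssim(\la^2|t|)^{-1}+\min\big(\la|t|/\ell_1,\ \ell_1/(\la|t|)\big).
\]
Now $L\lesssim\langle x\rangle^{3\gamma}$. Summing a dyadic partition of unity and adding \eqref{free2} gives the weighted bound. Also $L\lesssim\langle\la\rangle^\gamma$. The functions $\langle\la\rangle^\gamma(1+\la^2\tau^2)^{-\gamma/2}\chi(\tau)$ form a bounded family in $C_0^\infty$, and the free Bessel potential is bounded on $L^1$. This gives the other bound. \qed

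\section{Proof of Theorem~\ref{thm:ball} outside a ball in $\R^d$, $d\ge4$}

Take $x$ and $y$ on opposite halves of the last coordinate axis. In this section $r=|x|\ge s=|y|=A\la^{1/3}$, where $A$ is a large constant, and $\rho=rs/(r+s)$. The length of the shortest paths from $x$ to $y$ is
\[
T_*=\sqrt{r^2-1}+\sqrt{s^2-1}+\arcsin(1/r)+\arcsin(1/s).
\]
We claim that, as $h\to0$, uniformly in $r\ge s$ and $h\tau\in\operatorname{supp}\chi$,
\begin{equation}\label{spot}
G-G_0=c_d\,\tau^{d-3}\rho\,(rs)^{-n/2}\big(e^{i\tau T_*}+O(1/A)+o(1)\big),\qquad c_d\ne0 .
\end{equation}

Separation of variables gives, with $k=l+(d-2)/2$ and $H_k=H_k^{(1)}$,
\[
G-G_0=c\,(rs)^{1-d/2}\sum_{l\ge0}(-1)^lN_l\,\frac{J_k(\tau)}{H_k(\tau)}H_k(\tau r)H_k(\tau s).
\]
Here $N_l$ is the dimension of the space of spherical harmonics of degree $l$. It is an increasing polynomial of degree $d-2$ in $l$. We use the classical uniform asymptotics of Bessel functions \cite{O}.

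The function $z^{1/2}|H_k(z)|$ is decreasing, and $|J_k(\tau)H_k(2\tau)|\lesssim e^{-ck}$ for $k\ge2\tau$. So the terms with $k>2\tau$ contribute $O((rs)^{-n/2}e^{-c\tau})$. For $k\le2\tau$ apply Debye's expansion, with phase $\phi(k,z)=\sqrt{z^2-k^2}-k\arccos(k/z)$, to $H_k(\tau r)$ and $H_k(\tau s)$. Its relative error is $O(1/(\tau s))$. We get
\[
G-G_0=c'\tau^{-1}(rs)^{-n/2}\Big(\sum_{k\le2\tau}B(k)e^{if(k)}\frac{J_k(\tau)}{H_k(\tau)}+O(\tau^{d-2})\Big),
\]
where
\begin{gather*}
B(k)=N_l\Big(1-\frac{k^2}{\tau^2r^2}\Big)^{-1/4}\Big(1-\frac{k^2}{\tau^2s^2}\Big)^{-1/4},\qquad f(k)=\phi(k,\tau r)+\phi(k,\tau s)+\pi k,\\
f'(k)=\arcsin\frac k{\tau r}+\arcsin\frac k{\tau s}\sim\frac k{\tau\rho},\qquad f(\tau)=\tau T_* .
\end{gather*}

We have $|J_k/H_k|\le1$, and this quotient decays exponentially in $(k-\tau)\tau^{-1/3}$ for $k\ge\tau$. For $k\le\tau-\tau^{1/3}$,
\[
\frac{J_k(\tau)}{H_k(\tau)}=\frac12+\frac i2e^{-2i\phi(k,\tau)}+O\big(\tau^{1/2}(\tau-k)^{-3/2}\big).
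\]
In this range the derivative of $f(k)-2\phi(k,\tau)$ is monotone and lies in $[c\tau^{-1/3},\pi+1]$. The Kusmin--Landau inequality and Abel summation therefore show that the sum equals
\[
\frac12\sum_{k\le\tau}B(k)e^{if(k)}+O(\tau^{d-5/3}).
\]
Since $d\ge4$, the terms with $k\le\tau^{3/4}$ total $O(\tau^{3(d-1)/4})=O(\tau^{d-5/3})$. On $\tau^{3/4}\le k\le\tau$ we sum by parts twice. The upper endpoint gives $(1+o(1))B(\tau)e^{if(\tau)}/(if'(\tau))$, of size $\tau^{d-2}\rho$. The remaining terms are $O(\tau^{d-9/4}\rho+\tau^2\rho^2\max k^{d-5})=o(\tau^{d-2}\rho)$. As $\tau^{1/3}/\rho=O(1/A)$, \eqref{spot} follows. We now fix $A$ large.

\smallskip\noindent\emph{The wave flow.} For $t\ge3s$, choose $r\ge s$ with $T_*=t$, and insert \eqref{spot} in \eqref{stone}. The main term of $\overline{G-G_0}$ does not oscillate. It contributes a quantity of modulus
\[
\sim\la^{d-1}\rho\,(rs)^{-n/2}\sim_A\la^d(\la t)^{-n/2}\la^\gamma .
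\]
The other terms, including $U_0$, are smaller by a factor $O(1/A)+o(1)$. This proves the first bound.

\smallskip\noindent\emph{The Schr\"odinger flow.} Now $D\sim h^{1/3}$ on $\Gamma$. Call a ball $B_j$ in \eqref{boxes} exceptional if it contains a point $p$ with $\si\le(2M(p))^{C_1}D$. The last coordinate of such a point satisfies $|p_d|\lesssim|b|+1/s\lesssim M(p)^Ch^{1/3}$. Hence
\[
\psi(p)=r+s+\frac1{2\rho}+O\Big(\frac{p_d^2}s+\frac{|p_d|}{s^2}+\frac1{s^3}\Big)=T_*+O(M(p)^Ch).
\]
Put $A_0=\la^{n-1}(\la T_*)^{-n/2}$. By Lemma~\ref{lem:geo}, the exceptional terms of \eqref{boxes} add up to $e^{i\tau T_*}a(\tau)$, with $(\tau\p_\tau)^ka=O(A_0\la^\gamma)$. The other terms add up to $O(A_0)$ and satisfy \eqref{main} with $L=1$. So by \eqref{schr} they contribute $O(t^{-d/2})$ to the kernel of $\chi(h\sqrt{-\Delta})e^{it\Delta}$, as does the free flow. Comparison with \eqref{spot} gives $|a(\tau)|\gtrsim A_0\la^\gamma$.

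Fix $\tau_0$ with $\chi(\tau_0)>0$. For $t\ge Ch^{2/3}$, choose $r\ge s$ with $T_*=2t\la\tau_0$. Stationary phase, with large parameter $\la^2t$, gives
\[
\Big|\int e^{-it\tau^2+i\tau T_*}\chi(h\tau)a(\tau)\,\tau\,d\tau\Big|\sim t^{-1/2}\la A_0\la^\gamma\sim t^{-d/2}\la^\gamma .
\]
The conjugate term has no critical point and is negligible. This proves the second bound.

Finally, for $\gamma'\ge0$ and $h\le1$, the operator $\chi(h\sqrt{-\Delta})(1-\Delta)^{\gamma'/2}$ has norm $O(h^{-\gamma'})$ on $L^1(\Omega)$ \cite{IMT}. The kernel above is symmetric, and $|y|\sim h^{-1/3}$. Letting $h\to0$ with $t$ fixed shows that both estimates of Theorem~\ref{thm:main}(2) fail if $\gamma$ is replaced by any $\gamma'<\gamma$. Negative times follow by conjugation. \qed

\begin{thebibliography}{99}\small
\bibitem{ADL} X. Antoine, M. Darbas, Y. Y. Lu, An improved surface radiation condition for high-frequency acoustic scattering problems, Comput. Methods Appl. Mech. Engrg. 195 (2006).
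\bibitem{B} N. Burq, D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel, Acta Math. 180 (1998).
\bibitem{G} J. Galkowski, Distribution of resonances in scattering by thin barriers, Mem. Amer. Math. Soc. 259 (2019), arXiv:1404.3709.
\bibitem{H} L. H\"ormander, The Analysis of Linear Partial Differential Operators I, Springer, 1983.
\bibitem{II} F. Iandoli, O. Ivanovici, Dispersive estimates for the wave equation outside a cylinder in $\R^3$, arXiv:2203.16968.
\bibitem{I10} O. Ivanovici, On the Schr\"odinger equation outside strictly convex obstacles, Anal. PDE 3 (2010).
\bibitem{I20} O. Ivanovici, Dispersion for the wave and Schr\"odinger equations outside a ball and counterexamples, arXiv:2012.08366.
\bibitem{IL} O. Ivanovici, G. Lebeau, Dispersion for the wave and the Schr\"odinger equations outside strictly convex obstacles and counterexamples, C. R. Math. Acad. Sci. Paris 355 (2017), arXiv:1705.10994.
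\bibitem{IMT} T. Iwabuchi, T. Matsuyama, K. Taniguchi, Boundedness of spectral multipliers for Schr\"odinger operators on open sets, Rev. Mat. Iberoam. 34 (2018).
\bibitem{KT} M. Keel, T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
\bibitem{LSZ} D. Li, H. Smith, X. Zhang, Global well-posedness and scattering for defocusing energy-critical NLS in the exterior of balls with radial data, Math. Res. Lett. 19 (2012).
\bibitem{MT85} R. Melrose, M. Taylor, Near peak scattering and the corrected Kirchhoff approximation for a convex obstacle, Adv. Math. 55 (1985).
\bibitem{MT} R. Melrose, M. Taylor, Boundary Problems for Wave Equations with Grazing and Gliding Rays, monograph, 1987.
\bibitem{O} F. W. J. Olver, Asymptotics and Special Functions, Academic Press, 1974.
\bibitem{SS} H. Smith, C. Sogge, On the critical semilinear wave equation outside convex obstacles, J. Amer. Math. Soc. 8 (1995).
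\bibitem{SV} P. Stefanov, G. Vodev, Distribution of resonances for the Neumann problem in linear elasticity outside a strictly convex body, Duke Math. J. 78 (1995).
\bibitem{T} M. Taylor, Pseudodifferential Operators, Princeton Univ. Press, 1981.
\bibitem{V} B. Vainberg, Asymptotic Methods in Equations of Mathematical Physics, Gordon and Breach, 1989.
\end{thebibliography}

\end{document}
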